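\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\it Proof.}\ }{\hfill$\Box$\medskip}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\KK{{\cal K}}
\def\CC{{\cal C}}
\def\TT{{\cal T}}
\def\Min{{\rm Min}}

\begin{document}

\title{Semi-algebraic Range Reporting and Emptiness Searching\\
without Test Sets or Decomposition Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a family of semi-algebraic ranges of constant description
complexity in $\reals^d$. Sharir and Shaul showed that emptiness and
reporting queries for $\Gamma$ can be answered faster than general range
queries, provided that one can find a small \emph{test set} of auxiliary
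ranges, and can decompose the complement of their union into few simple
cells. We remove both requirements. Suppose only that the complement of the
union of any $m$ ranges of $\Gamma$ has $O^*(m^k)$ \emph{connected
components},\footnote{A bound $O^*(n^a)$ stands for $O(n^{a+\eps})$ for
every fixed $\eps>0$. The implied constant, and the structure that attains
the bound, may depend on $\eps$.} where $k\ge d-1$. Then $n$ points can be
preprocessed, in $O^*(n)$ time and storage, so that an emptiness query takes
$O^*(n^{1-1/k})$ time, and the $t$ points in a range can be reported in
$O(t)$ further time. For reporting on a pointer machine, the threshold $d-1$
cannot be lowered. We also obtain the following results.

(i) A shallow partition theorem that needs no test set, for every exponent
$k\ge1$.

(ii) In every dimension, the overlay of a constant number of minimization
diagrams of $n$ semi-algebraic $d$-variate functions can be decomposed into
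$O^*(n^d)$ cells of constant complexity. Even for the undecomposed overlay
of two diagrams, this bound was known only for $d\le3$.

(iii) In every dimension, an arrangement of $n$ semi-algebraic sets in
$\reals^d$ can be decomposed into $O(n^{d+\eps})$ cells whose complexity is
a constant independent of $\eps$.

(iv) With linear storage, fullness queries with convex ranges in $\reals^d$
take $O^*(n^{1-1/(d-1)})$ time, and ray shooting amid balls in $\reals^d$
takes $O^*(n^{1-1/d})$ time.
\end{abstract}

\section{Introduction}

This paper shows that the cost of semi-algebraic range emptiness and
reporting queries can be bounded in terms of a single topological quantity,
the number of connected components that remain when ranges are removed from
space.

\paragraph{Range reporting and emptiness searching.}
We are given a set $P$ of $n$ points in $\reals^d$ and a family $\Gamma$ of
semi-algebraic ranges of constant description complexity. A query specifies
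$\gamma\in\Gamma$ and asks whether $P\cap\gamma$ is empty, or asks for its
$t$ points. With linear storage, general range searching answers it in
$O^*(n^{1-1/d})+O(t)$ time~\cite{AMS,MP}. For halfspaces,
Matou\v{s}ek~\cite{Ma} lowered the exponent to $1-1/\lfloor d/2\rfloor$, by
means of partitions that serve only the \emph{shallow} ranges, those that
contain few points.

Sharir and Shaul~\cite{SS} carried this method over to semi-algebraic
ranges. Their Extended Partition Theorem leads to query time
$O^*(n^{1-1/k})+O(t)$ under two hypotheses. First, there must be a small
\emph{test set} $Q$ of shallow ranges, such that each shallow range of
$\Gamma$ is covered by $O(1)$ members of $Q$. Second, the complement of the
union of any $m$ members of $Q$ must have a decomposition into $O^*(m^k)$
cells of constant complexity. The members of $Q$ are usually more
complicated than the ranges of $\Gamma$, so bounds known for $\Gamma$ do not
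apply to them. Test sets have therefore been analyzed one problem at a
time~\cite{AES24,AKS,SS}.

\paragraph{The decomposition problem.}
The second hypothesis runs into an old difficulty. For an arrangement of $m$
semi-algebraic sets in $\reals^d$, $d\ge4$, the best known bound on the size
of the vertical decomposition is $O^*(m^{2d-4})$~\cite{CEGS,Ko}. Agarwal,
Ezra and Sharir~\cite{AES26} recently proved the bound $O^*(m^2+\psi(m))$
for the complement of a union in $\reals^3$, where $\psi(m)$ bounds the
complexity of the union of at most $m$ of the sets. They also proved the
bound $O^*(m^3)$ for the region below a lower envelope in $\reals^4$.
Polynomial partitioning splits a full arrangement into $O^*(m^d)$
regions~\cite{AAEZ}, but it uses degrees that grow as $\eps\to0$, and it has
not given better bounds for envelopes or unions (see the discussion
in~\cite{AES26}). To our knowledge, for $d\ge5$ nothing below the exponent
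$1-1/d$ was known even for the ranges that lie above the graph of a general
semi-algebraic function.

\paragraph{Our results.}
The \emph{holes} of a collection of ranges are the connected components,
bounded or not, of the complement of their union. Our main result,
Theorem~\ref{thm:main}, says that if any $m$ ranges of $\Gamma$ have
$O^*(m^k)$ holes, with $k\ge d-1$, then $O^*(n)$ storage and preprocessing
suffice for query time
$$
O^*(n^{1-1/k})+O(t).
$$
No test set, decomposition, or general position is assumed, and the
vertices and other faces of the union need not be counted. For reporting on
a pointer machine the exponent is optimal at $k=d-1$, even among families
that have only one hole.

The proof rests on two further results. The first is that test sets are
never needed. If the complement of the union of any $m$ of the
\emph{original} ranges decomposes into $O^*(m^k)$ cells, for some $k\ge1$,
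then the above query time is attained with linear storage
(Theorems~\ref{thm:part} and~\ref{thm:tree}).

The second is a solution of the decomposition problem, up to the factor
$n^\eps$, for arrangements, envelopes and overlays of envelopes in all
dimensions (Theorems~\ref{thm:arr} and~\ref{thm:overlay}). In particular,
the overlay of two minimization diagrams of $n$ functions of $d$ variables
has complexity $O^*(n^d)$. This was proved for $d=2$ by Agarwal, Schwarzkopf
and Sharir~\cite{ASS} and for $d=3$ by Koltun and Sharir~\cite{KS}, and was
open for $d\ge4$. Our proof does not use the bound for a single
envelope~\cite{HS,Sh}. Its starting point is that if two functions both
attain the envelope in a cell, then their bisector crosses that cell. Hence,
in a partition with small crossing number, no two functions attain the
envelope in the same large set of cells.

\paragraph{Fullness searching and ray shooting.}
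For convex ranges in $\reals^d$, we can decide whether a range contains all
of $P$ in $O^*(n^{1-1/(d-1)})$ time, with linear storage. The exponent
in~\cite{SS} is $1-1/(2d-4)$ for $d\ge4$, and the best previous exponent for
$d\ge5$ was $1-1/d$. Ray shooting amid balls in $\reals^d$ takes
$O^*(n^{1-1/d})$ time. This extends the three-dimensional bound of~\cite{SS}
to all dimensions; it does not improve it for $d=3$.

\paragraph{Fat ranges and cylinders.}
Every planar family with near-linear union complexity admits query time
$O^*(1)+O(t)$. This settles the question raised in~\cite{SS} about fat
ranges other than triangles and circular caps. In $\reals^3$, the point
nearest to a query line can be found in $O^*(n^{1/2})$ time with linear
storage. The bound in~\cite{AES24} is $O^*(n^{2/3})$, and $O^*(n^{1/2})$ is
obtained there and in~\cite{AE} for a fixed distance threshold.

\paragraph{Related work.}
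Several of our tools are borrowed. The halving scheme in
Section~\ref{sec:part} and the way we search partition trees come
from~\cite{AM,Ma,SS}. The combination of linear programming duality with
$\eps$-nets is familiar from piercing and covering problems~\cite{AK,BG}.
Lemma~\ref{lem:limit} is an elementary case of the definability of limit
sets in o-minimal structures~\cite{MS}. On the real line, the counting in
Lemma~\ref{lem:key} is a known step in the study of Davenport--Schinzel
sequences, where one bounds the number of symbols that occur in many blocks
(see~\cite{Ni}). Reducing an arrangement to envelopes by fixing the floor of
a cell is also the first step of vertical decomposition~\cite{AES26,CEGS,Ko}.

\section{Preliminaries and notations}

\paragraph{Semi-algebraic sets.}
A subset of $\reals^d$ has \emph{complexity at most $b$} if it is a Boolean
combination of sign conditions on at most $b$ polynomials of degree at most
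$b$. Unless stated otherwise, \emph{constant complexity} means complexity
bounded in terms of $d$ and of the complexity $b$ of the input sets. By
quantifier elimination, a first-order formula of bounded size defines a set
of bounded complexity; see~\cite{BPR} for this and for the other facts of
real algebraic geometry that we use. A set $\gamma$ \emph{crosses} a set $s$
if it meets $s$ without containing it.

\paragraph{Elementary cells and prisms.}
An \emph{elementary cell} is a set of constant complexity homeomorphic to an
open ball of some dimension. A \emph{prism} is either the graph of a
continuous function on a set in $\reals^{d-1}$, called its \emph{base}, or
the open band between two such graphs $f<g$, where $f\equiv-\infty$ and
$g\equiv+\infty$ are allowed. Given $m\ge2$ sets of complexity at most $b$,
their \emph{cylindrical algebraic decomposition} (CAD) partitions $\reals^d$
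into $m^{O(1)}$ elementary cells, none crossed by any of the
sets~\cite{BPR,CEGS}. The complexity of the cells depends only on $d$ and
$b$, and not on $m$. Each cell is a prism, and a $j$-dimensional cell
projects injectively to some $j$ of the coordinates.

\paragraph{Shallow ranges and partitions.}
A range is \emph{$h$-shallow} for a finite multiset $P$ if it contains at
most $h$ of its points. An \emph{elementary cell partition} of $P$ is a
partition into subsets $P_i$, together with elementary cells
$s_i\supseteq P_i$. The cells may overlap.

\paragraph{Random samples.}
Any $M$ polynomials of bounded degree in a bounded number of variables have
$M^{O(1)}$ sign patterns. Hence a set system has bounded VC-dimension
whenever membership is expressed by a first-order formula of bounded size in
real parameters that describe the elements and the sets. We use the
following form of the sampling theorem.

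\begin{lemma}[Li, Long and Srinivasan~\cite{LLS}]\label{lem:sample}
Let $\mu$ be a finitely supported distribution on the ground set of a set
system of VC-dimension at most $D$, where $D\ge1$. Let $\hat\mu$ be the
empirical distribution of $M\ge2$ independent draws. With probability at
least $9/10$, every set $Z$ of the system satisfies
$$
\hat\mu(Z)\le2\mu(Z)+\frac{cD\log M}{M}
\qquad\mbox{and}\qquad
\mu(Z)\le2\hat\mu(Z)+\frac{cD\log M}{M},
$$
where $c$ is an absolute constant.
\end{lemma}

\paragraph{The minimax theorem.}
Let $Q$ be a finite set, let $\TT$ be any set, and let
$u:\TT\times Q\to\reals$ take finitely many values. Suppose that for every
distribution $\nu$ on $Q$ there is $T\in\TT$ with
${\mathbb E}_{q\sim\nu}\,u(T,q)\le\eta$. Then there is a finitely supported
distribution on $\TT$ with ${\mathbb E}_T\,u(T,q)\le\eta$ for all $q\in Q$.
By continuity, it suffices to check the hypothesis for rational $\nu$.

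\paragraph{Limits of semi-algebraic sets.}
Identify the subsets of $\reals^d$ with the points of the compact space
$\{0,1\}^{\reals^d}$, with the product topology. Let $\KK_b$ be the closure
of the class of sets of complexity at most $b$.

\begin{lemma}\label{lem:limit}
$\KK_b$ is compact, and its members have complexity at most
$b\binom{d+b}{d}$.
\end{lemma}

\begin{proof}
Compactness follows from Tychonoff's theorem. Let $\ell_i$ be linear forms
on an $L$-dimensional real vector space, and fix an ultrafilter on the index
set. We claim that there are linear forms $q_1,\ldots,q_L$ such that, for
every vector $v$, $\lim_i{\rm sign}\,\ell_i(v)$ is the sign of the first
nonzero number among $q_1(v),\ldots,q_L(v)$, and is $0$ if there is none.
This is trivial if almost all $\ell_i$ are zero. Otherwise put
$q_1=\lim_i\ell_i/\|\ell_i\|\ne0$. This form gives the limit sign outside
its kernel, and on the kernel we apply induction on $L$.

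A member of $\KK_b$ is the limit, along an ultrafilter, of sets of
complexity at most $b$. We may assume that these all use the same Boolean
combination. A polynomial of degree at most $b$ is a linear form in the
vector of $L=\binom{d+b}{d}$ monomials. By the claim, the limit set is
determined by the signs of $bL$ polynomials of degree at most $b$.
\end{proof}

For arbitrary fixed $\gamma\subseteq\reals^d$, each of the conditions
$$
s\subseteq\gamma,\qquad s\cap\gamma=\emptyset,\qquad s\cap s'=\emptyset,
\qquad \gamma\subseteq s_1\cup\cdots\cup s_j
$$
on members of $\KK_b$ is closed. So are finite disjunctions and arbitrary
conjunctions of closed conditions. If every finite part of a system of
closed conditions on $N$ members of $\KK_b$ has a solution, then so does the
whole system. We refer to this as \emph{compactness}.

\paragraph{Model of computation.}
In algorithmic statements $\Gamma$ is a \emph{semi-algebraic family}: its
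ranges are the fibers of one fixed semi-algebraic set over a semi-algebraic
set of parameters. We use the real RAM in which roots of polynomials of
constant degree can be computed in constant time. A first-order statement of
constant size can then be decided, and a witness found, in constant
time~\cite{BPR}. For constants $\eta$ and $b$, one can compute in $O(n)$
deterministic time an \emph{$\eta$-approximation} of an $n$-point set $P$.
This is a subset $A$ of constant size such that $|A\cap s|/|A|$ and
$|P\cap s|/n$ differ by at most $\eta$, for all $s$ of complexity at most
$b$~\cite{CM}. Taking $s$ to be a point of $A$ shows that
$|A|\ge1/(\eta+1/n)$.

\section{Shallow partitions without test sets}\label{sec:part}

Part (a) of the next theorem replaces the Extended Partition Theorem
of~\cite{SS}. Part (b) is essentially due to Agarwal and
Matou\v{s}ek~\cite{AM}. We need it later, and the same proof gives both.

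\begin{theorem}[Partition Theorem]\label{thm:part}
Let $\Gamma$ be any family of sets of complexity at most $b$ in $\reals^d$,
and let $a,k\ge1$ be constants. Let $P$ be a multiset of $n$ points, and let
$2\le r\le n$.

\noindent{\rm(a)} Suppose that, for all $m$, the complement of the union of
any $m$ ranges is a union of at most $am^k$ sets of complexity at most $b$.
Then $P$ has an elementary cell partition into $O(r)$ subsets of size at
most $n/r$, such that every $(n/r)$-shallow range meets
$O(r^{1-1/k}\log^2r)$ cells.

\noindent{\rm(b)} Suppose that, for all $m$ and any $m$ ranges, $\reals^d$
is a union of at most $am^k$ sets of complexity at most $b$ that are crossed
by none of these ranges. Then $P$ has such a partition in which every range
crosses $O(r^{1-1/k}\log^2r)$ cells.

\noindent In both cases the complexity of the cells depends only on $d$ and
$b$.
\end{theorem}

Put $h=n/r$. In case (a), let $\Gamma_0$ consist of the $h$-shallow ranges,
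and say that $\gamma$ \emph{conflicts} with $s$ if it meets $s$. In case
(b), let $\Gamma_0=\Gamma$, and let conflict mean crossing. In either case,
for any $m$ members of $\Gamma_0$ there are at most $am^k$ sets of
complexity at most $b$ that conflict with none of them and contain all but
at most $mh$ points of $P$.

We first treat a finite set of ranges. The point of the lemma is that its
bound does not involve the size of this set.

\begin{lemma}\label{lem:half}
Let $Q\subseteq\Gamma_0$ be finite, and let $P'\subseteq P$ have $r'h$
points, where $r'\ge16^k$. There are $O(r')$ disjoint subsets of $P'$, of
size at most $h$, which together contain at least half of $P'$, and
enclosing sets of complexity at most $b$, such that each $\gamma\in Q$
conflicts with $O(r'^{\,1-1/k}\log r')$ of the enclosing sets.
\end{lemma}

\begin{proof}
We may assume $Q\ne\emptyset$. Put $m=\lfloor r'^{\,1/k}/8\rfloor\ge2$ and
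$N=\lceil(a+2)r'\rceil$. A \emph{scheme} is a list of $N$ pairs $(S,s)$,
where the sets $S$ are disjoint subsets of $P'$ of size at most $h$ that
contain at least $7/8$ of $P'$, and $s\supseteq S$ has complexity at most
$b$.

Let $\nu$ be a distribution on $Q$. By Lemma~\ref{lem:sample}, there are $m$
ranges of $Q$ with the following property. Any set of complexity at most $b$
that conflicts with none of them conflicts with a $\nu$-random range with
probability at most $\eta=O((\log m)/m)$. Take the at most $am^k\le ar'$
sets supplied by the hypothesis for these ranges. They contain all but
$mh\le|P'|/8$ points of $P'$. Assign each covered point to one set that
contains it, and split the points of each set into groups of size
$\lfloor h\rfloor\ge h/2$ and at most one smaller group. After padding with
pairs $(\emptyset,\emptyset)$ we have a scheme, and a $\nu$-random range
conflicts with an expected fraction at most $\eta$ of its $N$ sets $s$.

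By the minimax theorem there is a random scheme for which this expected
fraction is at most $\eta$ for \emph{each} $\gamma\in Q$. Draw $3N$ pairs
independently, each by drawing a scheme and then a uniformly random pair of
it. By Lemma~\ref{lem:sample}, with probability at least $9/10$ every
$\gamma\in Q$ conflicts with at most
$6N\eta+O(\log N)=O(r'^{\,1-1/k}\log r')$ of the drawn sets.

Let $\pi_p$ be the probability that $p\in P'$ belongs to a subset of the
random scheme. The average of $\pi_p$ is at least $7/8$. The point $p$ lies
in no drawn subset with probability at most
$e^{-3\pi_p}\le1-\pi_p+e^{-3}$. So the expected fraction of missed points is
below $1/4$, and with probability at least $1/2$ the drawn subsets contain
half of $P'$. Fix an outcome with both properties, and keep each point in
only one subset.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:part}.}
Fix a finite $Q\subseteq\Gamma_0$. Apply Lemma~\ref{lem:half} repeatedly to
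the points not yet used, until fewer than $16^kh$ remain. Split these into
$O(1)$ subsets enclosed by $\reals^d$. There are $O(\log r)$ rounds, and
$r'$ at least halves in each. After padding, we obtain $N_0=O(r)$ sets
$s_i\in\KK_b$ such that
\begin{itemize}
\item[(1)] $P$ can be partitioned into subsets $P_i\subseteq s_i$ of size at
most $h$, and
\item[(2)] each $\gamma\in Q$ conflicts with at most
$\kappa=O(r^{1-1/k}\log^2r)$ of the $s_i$.
\end{itemize}
Neither $N_0$ nor $\kappa$ depends on $Q$. Condition (1) is closed, and so
is condition (2) for each single $\gamma$. By compactness, some choice of
the $s_i$ satisfies (1), and satisfies (2) for all $\gamma\in\Gamma_0$. By
Lemma~\ref{lem:limit} these sets have constant complexity. Finally, use CAD
to split each $s_i$ into $O(1)$ elementary cells, and split $P_i$
accordingly. \hfill$\Box$

\paragraph{Partition trees.}
Although the proof is not constructive, we need the theorem only for
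instances of constant size, and these can be solved by exhaustive methods.

\begin{theorem}\label{thm:tree}
Let $\Gamma$ be a semi-algebraic family in $\reals^d$, and let $k\ge1$.
Suppose that the complement of the union of any $m$ ranges is a union of
$O^*(m^k)$ sets of constant complexity. Then $n$ points can be preprocessed
in $O(n\log n)$ time into a structure of size $O(n)$ that answers an
emptiness query in $O^*(n^{1-1/k})$ time and a reporting query in
$O^*(n^{1-1/k})+O(t)$ time.
\end{theorem}

\begin{proof}
Fix $\eps>0$ and a large constant $r$. Let $N=O(r)$ and
$\kappa=O(r^{1-1/k+\eps}\log^2r)$ be the bounds of
Theorem~\ref{thm:part}(a) for the exponent $k+\eps$.

Consider a node $v$ with a set $P_v$ of $n_v$ points, where $n_v$ exceeds a
large constant. Put $\eta=2^{-N-1}/r$. Compute an $\eta$-approximation $A$
of $P_v$ for the ranges and for the Boolean combinations of $N$ elementary
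cells. By Theorem~\ref{thm:part}(a), there are $N$ sets $s_i$ of constant
complexity, and a partition of $A$ into subsets $A_i\subseteq s_i$ of size
at most $|A|/r$, such that each range that is $(|A|/r)$-shallow for $A$
meets at most $\kappa$ of the $s_i$. This is a first-order statement of
constant size, so we find the $s_i$ and $A_i$ in constant time.

For each atom $Z$ of the Boolean algebra generated by the $s_i$, and each
$i$, give the $i$-th child $\lfloor n_v|A_i\cap Z|/|A|\rfloor$ points of
$P_v\cap Z$, or as many as remain. At most $2^N(\eta n_v+N)\le n_v/r$ points
are left over. They form one more child, with cell $\reals^d$. Each child
thus has at most $n_v/r$ points, and a range that contains at most
$n_v/(2r)$ points of $P_v$ meets at most $\kappa+1$ of the cells. We recurse
on the nonempty children. The tree has size $O(n)$ and is built in
$O(n\log n)$ time.

A query $\gamma$ that reaches $v$ continues to the children whose cells it
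meets, if there are at most $\kappa+1$ of them. Otherwise $\gamma$ contains
more than $n_v/(2r)$ points of $P_v$. An emptiness query then stops, and a
reporting query scans $P_v$, at a cost proportional to the output. Apart
from the scans, $O((\kappa+1)^{\log_rn})=O(n^{1-1/k+2\eps})$ nodes are
visited, if $r$ is large enough.
\end{proof}

\section{Decomposing envelopes, overlays and arrangements}\label{sec:dec}

A \emph{ranking} over $\reals^d$, of complexity $b$, is a finite set $F$
with a total preorder $\preceq_x$ for each $x\in\reals^d$, such that each
set $\{x\mid f\preceq_xg\}$ has complexity at most $b$. Let $\Min_F(x)$ be
the set of minimal elements of $\preceq_x$. The main example is a collection
of semi-algebraic functions, ordered by their values at $x$. They need not
be continuous, and a partial function is given the value $+\infty$ outside
its domain.

\begin{theorem}\label{thm:arr}
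Given $n$ sets of complexity at most $b$ in $\reals^d$, and $\eps>0$, one
can partition $\reals^d$ into $O(n^{d+\eps})$ elementary cells, none of
which is crossed by any of the sets.
\end{theorem}

\begin{theorem}\label{thm:overlay}
Let $F_1,\ldots,F_c$ be a constant number of rankings over $\reals^d$, of
complexity $b$ and total size $n$, and let $\eps>0$. One can partition
$\reals^d$ into $O(n^{d+\eps})$ elementary cells, on each of which all the
sets $\Min_{F_j}(x)$ are constant.
\end{theorem}

In both theorems the complexity of the cells depends only on $d$ and $b$.
A face of the overlay of the minimization diagrams is a maximal connected
set on which all the $\Min_{F_j}$ are constant. Each face is a union of
cells, so the overlay has $O(n^{d+\eps})$ faces.

We prove the two theorems together, by induction on $d$.
Theorem~\ref{thm:arr} is trivial for $d=1$. We show that
Theorem~\ref{thm:arr} in $\reals^d$ implies Theorem~\ref{thm:overlay} in
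$\reals^d$, and that the two together imply Theorem~\ref{thm:arr} in
$\reals^{d+1}$.

Let $\tau\subseteq\reals^d$. An element $f\in F_j$ is \emph{active} in
$\tau$ if $f\in\Min_{F_j}(x)$ for some $x\in\tau$. Two elements $f,g$ of the
same ranking are \emph{tied} on $\tau$ if $f\preceq_xg\preceq_xf$ for all
$x\in\tau$. This is an equivalence relation. Let $n(\tau)$ be the number of
its classes that consist of active elements, summed over the $c$ rankings.

\begin{lemma}\label{lem:key}
Let $\tau_1,\ldots,\tau_N$ be subsets of $\reals^d$, and suppose that each
set $\{x\mid f\preceq_xg\}$ crosses at most $\lambda$ of them. Then
$$
\sum_{i=1}^Nn(\tau_i)\le2\lambda n+cN2^N .
$$
\end{lemma}

\begin{proof}
For each $i$, choose a representative of each active class in $\tau_i$. Let
$I(f)$ be the set of indices $i$ for which $f$ is chosen. The sum in
question is $\sum_f|I(f)|$.

Let $f\ne g$ belong to the same ranking, and let $i\in I(f)\cap I(g)$. Both
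$\{x\mid f\preceq_xg\}$ and $\{x\mid g\preceq_xf\}$ meet $\tau_i$, because
$f$ and $g$ are active there. They do not both contain $\tau_i$, because $f$
and $g$ are not tied there. So one of them crosses $\tau_i$, and therefore
$|I(f)\cap I(g)|\le2\lambda$. It follows that, within a ranking, the sets
$I(f)$ of size greater than $2\lambda$ are distinct. There are thus at most
$c2^N$ elements with $|I(f)|>2\lambda$, and each contributes at most $N$.
\end{proof}

\begin{lemma}\label{lem:cover}
Assume Theorem~\ref{thm:arr} in $\reals^d$. For every $\delta>0$ there is a
constant $C$ with the following property. If $r\ge2$ and $n$ is large enough
in terms of $r$, then $\reals^d$ can be covered by at most $Cr\log r$ sets
$\tau$ with $n(\tau)\le Cnr^{-1/d+\delta}$. The complexity of these sets
depends only on $d$ and $b$.
\end{lemma}

\begin{proof}
Let $X\subset\reals^d$ be finite, and let $\mu$ be a rational distribution
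on $X$. Represent $\mu$ by a multiset of at least $r$ points. By
Theorem~\ref{thm:arr}, we may apply Theorem~\ref{thm:part}(b) to the family
of all sets of complexity at most $b$, with $k$ slightly larger than $d$. We
get at most $N=O(r)$ cells $\tau_i$, each assigned at most a $1/r$ fraction
of the points, such that each set of complexity at most $b$ crosses at most
$\lambda=O(r^{1-1/d+\delta})$ cells. Take $\lambda\ge1$.

If $n\ge cN2^N$, Lemma~\ref{lem:key} gives $\sum_in(\tau_i)\le3\lambda n$.
Call a set $\tau$ \emph{light} if $n(\tau)\le6\lambda n/r$. At most $r/2$
cells fail to be light, and at most half of the points are assigned to them.
So some light cell has $\mu$-measure at least $1/(2N)$.

By the minimax theorem, there is a random light cell that contains each
$x\in X$ with probability at least $1/(2N)$. By Lemma~\ref{lem:sample}, some
$O(r\log r)$ light cells cover $X$. This number does not depend on $X$.

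Lightness is a closed condition. Indeed, $\tau$ is light if and only if
there is a set $G$ of at most $6\lambda n/r$ elements such that, for each
$j$ and each $f\in F_j$, either
$\tau\subseteq\{x\mid f\notin\Min_{F_j}(x)\}$, or
$\tau\subseteq\{x\mid f\preceq_xg\preceq_xf\}$ for some $g\in G\cap F_j$.
By compactness and Lemma~\ref{lem:limit}, $O(r\log r)$ light sets of
constant complexity cover all of $\reals^d$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:overlay} in $\reals^d$.}
Put $B=\lceil Cr\log r\rceil$ and $q=Cr^{-1/d+\delta}$. Choose $\delta$
small and then the constant $r$ large, so that $q\le1/2$ and
$B\le q^{-(d+\eps/2)}$.

We build a tree in which every node has a region and a subset of each
ranking. The root has the region $\reals^d$ and the full rankings. If a node
has more than a suitable constant number of elements, apply
Lemma~\ref{lem:cover} to its rankings, and let $\tau_1,\ldots,\tau_B$ be the
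cover. The region of the $i$-th child is the intersection of the parent's
region with $\tau_i\setminus(\tau_1\cup\cdots\cup\tau_{i-1})$. This child
keeps one representative of each class that is active in $\tau_i$. For
$x\in\tau_i$, the minimal elements of a ranking of the parent are exactly
the members of the classes whose representatives are minimal in the child.
By induction, on the region of a leaf the minimal elements at the leaf
determine those at the root.

The number of elements shrinks by a factor of at least $1/q$ per level. So
the tree has depth $O(\log n)$ and $O(n^{d+\eps/2})$ leaves. For each leaf,
take the $O(\log n)$ covering sets used at its ancestors and the $O(1)$ sets
$\{x\mid f\preceq_xg\}$ of its own elements. Form their CAD, and keep the
cells that lie in the region of the leaf. This gives $(\log n)^{O(1)}$ cells
per leaf, and all the $\Min_{F_j}$ are constant on each of them. Every set
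that enters a CAD has complexity bounded in terms of $d$ and $b$, so the
same is true of the cells. \hfill$\Box$

\medskip
Call a set \emph{vertically convex} if it meets every line parallel to the
last coordinate axis in an interval, possibly empty. Examples are convex
sets and the regions below or above the graph of a function.

\begin{corollary}\label{cor:vert}
The intersection of $n$ vertically convex sets of complexity at most $b$ in
$\reals^{d+1}$ can be partitioned into $O(n^{d+\eps})$ elementary cells.
\end{corollary}

\begin{proof}
Let $V_1,\ldots,V_n$ be the sets. Let $V_i^\downarrow$ (resp.,
$V_i^\uparrow$) consist of the points that lie on or vertically below
(resp., above) a point of $V_i$. Then $V_i=V_i^\downarrow\cap V_i^\uparrow$.
The fibers of the sets $V_i^\downarrow$ over $x\in\reals^d$ are totally
preordered by inclusion. This defines a ranking, and the sets $V_i^\uparrow$
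define another. Apply Theorem~\ref{thm:overlay} to the two rankings. Over a
resulting cell $\tau$, the intersection equals
$(\tau\times\reals)\cap V_i^\downarrow\cap V_j^\uparrow$ for fixed $i$ and
$j$. This set has constant complexity, and we split it by CAD.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:arr} in $\reals^{d+1}$.}
Write points as $(x,z)$, with $x\in\reals^d$. After a generic rotation, each
of the $O(n)$ nonconstant polynomials $p$ that define the sets has a nonzero
constant as its leading coefficient in $z$. For each $p$ and each $j\le b$,
consider the function that maps $x$ to the $j$-th smallest real root of
$p(x,\cdot)$, or to $+\infty$ if there is none. Call these functions
$f_1,\ldots,f_m$, so $m=O(n)$, and put $f_0\equiv-\infty$. The union $Z$ of
the zero sets is the union of the graphs of $f_1,\ldots,f_m$.

For each $i\ge1$, apply Theorem~\ref{thm:arr} in $\reals^d$ to the sets
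$\{x\mid(x,f_i(x))\in S\}$, where $S$ is an input set or one of the graphs.
Lift the cells to the graph of $f_i$, discard those that lie on an earlier
graph, and split each of the others by CAD. This partitions $Z$ into
$O(n^{d+1+\eps})$ uncrossed cells.

For $0\le i\le m$, let $B_i$ be the set of points $(x,z)$ that satisfy
$$
z>f_i(x),\qquad f_j(x)\notin(f_i(x),z]\ \mbox{ for all $j$},\qquad
f_j(x)\ne f_i(x)\ \mbox{ for all $j<i$}.
$$
The sets $B_i$ partition $\reals^{d+1}\setminus Z$ according to the first
graph below a point. Each of the $O(n)$ displayed conditions defines a
vertically convex set of constant complexity. By Corollary~\ref{cor:vert},
each $B_i$ splits into $O(n^{d+\eps})$ elementary cells. These are connected
and avoid $Z$, so every polynomial has constant sign on each of them. This
completes the induction. \hfill$\Box$

\begin{corollary}[Cuttings]\label{cor:cut}
Let $\Sigma\subseteq\reals^d$ have complexity at most $b$ and dimension at
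most $e$, where $1\le e\le d$. Given finitely many weighted sets of
complexity at most $b$, and $r\ge2$, one can partition $\Sigma$ into
$O^*(r^e)$ sets of constant complexity, each crossed by at most a $1/r$
fraction of the total weight.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:sample}, it suffices that the parts not be crossed by a
suitable sample of $O(r\log r)$ of the sets. Split $\Sigma$ into $O(1)$
cells by CAD. Project each cell, with the traces of the sampled sets on it,
injectively to $e$ coordinates, and apply Theorem~\ref{thm:arr} in
$\reals^e$.
\end{proof}

\section{Range reporting and emptiness searching with few holes}

We now drop the decomposition hypothesis as well.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a semi-algebraic family in $\reals^d$, $d\ge2$, and let
$k\ge d-1$. Suppose that the complement of the union of any $m$ ranges has
$O^*(m^k)$ connected components. Then $n$ points can be preprocessed in
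$O^*(n)$ time into a structure of size $O^*(n)$ that answers an emptiness
query in $O^*(n^{1-1/k})$ time and a reporting query in
$O^*(n^{1-1/k})+O(t)$ time.
\end{theorem}

In place of a partition we use a collection of sets with small overlap, from
which each query selects a cover of its own.

\begin{theorem}[Covering Theorem]\label{thm:covering}
Let $\Gamma$ be any family of sets of complexity at most $b$ in $\reals^d$,
$d\ge2$. Suppose that any $m\ge1$ ranges have at most $am^k$ holes, where
$k\ge d-1$. For every $\eps>0$ there is a constant $C$ such that, for every
set $P$ of $n$ points and every $r$ with $C\le r\le n$, there is a
collection $\CC$ of at most $r^{1+\eps}$ sets with the following properties.

\noindent{\rm(i)} Each member of $\CC$ contains at most $n/r$ points of $P$,
and is a union of at most $r^C$ sets of complexity at most $C$.

\noindent{\rm(ii)} Every $(n/r^3)$-shallow range is covered by at most
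$r^{1-1/k+\eps}$ pairwise disjoint members of $\CC$.
\end{theorem}

The main step is the following substitute for a shallow cutting lemma.

\begin{lemma}\label{lem:layers}
Let $\Gamma$ be as in Theorem~\ref{thm:covering}. For every $0<\eps\le1$
there is a constant $C$ such that the following holds for every $\rho\ge C$
and every distribution $\nu$ on a finite set $Q\subseteq\Gamma$. There are a
union $U$ of at most $\rho^2$ ranges of $Q$, and at most $\rho^{k+\eps}$
pairs $(X,W)$ with $X\subseteq\reals^d\setminus U$, $W\subseteq Q$ and
$\nu(W)\le1/\rho$, such that:

\noindent{\rm(i)} Each point of $\reals^d$ lies in $X$ for at most $C$
pairs.

\noindent{\rm(ii)} For each $\gamma\in Q$, the sets $X$ of the pairs with
$\gamma\in W$ are pairwise disjoint and cover $\gamma\setminus U$.

\noindent{\rm(iii)} Each $X$ is a union of at most $\rho^C$ sets of
complexity at most $C$.
\end{lemma}

The idea is to cut through the holes of a sample of ranges. Every free point
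is then connected to an anchor on a set of dimension $d-1$. The anchors can
be partitioned at $(d-1)$-dimensional cost. Connectivity confines the points
with nearby anchors to a region between two envelopes, to which
Corollary~\ref{cor:vert} applies.

\medskip
\begin{proof}
Put $e=d-1\le k$. Fix a small $\delta>0$, depending on $\eps$ and $k$, and
put
$$
r_1=\rho^{\delta^3},\qquad r_2=\rho^{\delta^2},\qquad r_3=\rho^{\delta}.
$$
We describe a refinement step that is iterated to depth at most
$L=\lceil\delta^{-3}\rceil$. In this proof, constants and constant
complexities may depend on $\delta$, but not on $\rho$, $Q$ or $\nu$. We
take $\rho$ large in terms of them.

Partition each $\gamma\in Q$, once and for all, into $O(1)$ prisms of
constant complexity. For a prism $\pi$ with base $\beta$, let $\pi^+$ and
$\pi^-$ be the parts of $\beta\times\reals$ above and below $\pi$. The
functions that bound $\pi$ are continuous, so
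\begin{equation}\label{eq:side}
\mbox{a connected subset of $(\beta\times\reals)\setminus\pi$ lies in
$\pi^+$ or in $\pi^-$.}
\end{equation}

A \emph{layer of weight $w$} consists of a union $U$ of ranges of $Q$ and a
collection of triples $(\Delta,X,W)$. Here $\Delta$ has constant complexity,
$X$ is a union of connected components of $\Delta\setminus U$, and
$W\subseteq Q$ satisfies $\nu(W)\le w$. The sets $X$ of a layer are required
to be pairwise disjoint. Note that if we intersect both $\Delta$ and $X$
with the same set, then $X$ remains a union of components of
$\Delta\setminus U$.

Take a layer of weight $w>1/\rho$ with $N\le\rho^{k+1}$ triples. We refine
it into three layers, of weights $w/r_1$, $w/r_2$ and $w/r_3$, which share a
set $U'\supseteq U$.

\smallskip\noindent\emph{Step 1: Sampling.}
Call $Z\subseteq Q$ \emph{simple} if it is defined by a first-order formula
of bounded size, with real parameters, in the coefficients that describe a
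range and its prisms. We fix the bound large enough for the two uses in
Steps 4 and 5; it does not depend on the sample. Consider the sets
$W\cap Z$, where $W$ belongs to a triple and $Z$ is simple. They have at
most $Nj^{O(1)}$ traces on any $j\ge2$ ranges, so their VC-dimension is
$O(\log\rho)$. By Lemma~\ref{lem:sample} there is a set $R\subseteq Q$ of
$O((r_3/w)\log^2\rho)$ ranges such that, for all such $W$ and $Z$,
\begin{equation}\label{eq:net}
|R\cap W|=O(r_3\log^2\rho),\qquad\mbox{and}\qquad
R\cap W\cap Z=\emptyset\ \Longrightarrow\ \nu(W\cap Z)\le\frac{w}{2r_3}.
\end{equation}
Put $U'=U\cup\bigcup R$. Replace each $X$ by $X\setminus U'$, which is a
union of components of $\Delta\setminus U'$.

\smallskip\noindent\emph{Step 2: Cutting the holes.}
Let $H$ be the number of holes, that is, of components of
$\reals^d\setminus U'$. If a hole lies in $\Delta$ and meets $X$, then it
lies in $X$. For a triple whose set $X$ contains $j$ holes, choose a point
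in each of them, and take the hyperplanes orthogonal to the first axis
through these points. They partition space into at most $2j+1$ open slabs
and hyperplanes. Intersect $\Delta$ and $X$ with each of these parts, and
keep $W$. The sets $X$ are disjoint, so we now have at most $N+2H$ triples,
and in each of them
\begin{equation}\label{eq:nohole}
\mbox{no hole that meets $X$ lies in the interior of $\Delta$.}
\end{equation}
Steps 3--5 are applied to each of these triples $(\Delta,X,W)$.

\smallskip\noindent\emph{Step 3: The first layer.}
For $\tau\subseteq\reals^{d-1}$, let $W_\tau$ be the set of ranges of $W$
that have a prism whose base crosses $\tau$. By Corollary~\ref{cor:cut},
partition $\reals^{d-1}$ into $O^*(r_1^e)$ sets $\tau$ of constant
complexity with $\nu(W_\tau)\le w/r_1$. Let $\Delta_\tau$ and $X_\tau$ be
the intersections of $\Delta$ and $X$ with $\tau\times\reals$. The triples
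$(\Delta_\tau,X_\tau,W_\tau)$ go to the first layer.

\smallskip\noindent\emph{Step 4: The second layer.}
Fix $\tau$ with $X_\tau\ne\emptyset$. By~(\ref{eq:nohole}) we have
$\Delta_\tau\ne\reals^d$. Let $\varphi(y)$ be the distance from $y$ to
$\reals^d\setminus\Delta_\tau$. We claim that $\inf_Y\varphi=0$ for each
component $Y\subseteq X_\tau$ of $\Delta_\tau\setminus U'$. Otherwise the
closure of $Y$ lies in the interior of $\Delta_\tau$. Since $Y$ is open and
closed in $\Delta_\tau\setminus U'$, it is then open and closed in
$\reals^d\setminus U'$. So $Y$ is a hole, contrary to~(\ref{eq:nohole}).

There are finitely many such components, and each $\varphi(Y)$ is an
interval. Hence, for a small enough $\theta>0$, each of them meets
$$
\Sigma=\{y\in\Delta_\tau\mid\varphi(y)\in\{0,\theta\}\}.
$$
Choose an \emph{anchor} in $Y\cap\Sigma$ for each $Y$. The set $\Sigma$ has
constant complexity. Its two parts, where $\varphi=0$ and where
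$\varphi=\theta$, have empty interior, so $\dim\Sigma\le e$.

By Corollary~\ref{cor:cut}, partition $\Sigma$ into $O^*(r_2^e)$ sets
$\sigma$ of constant complexity with the following property: the ranges
$\gamma\in W$ for which $\gamma$, or $\pi^+$ for some prism $\pi$ of
$\gamma$, crosses $\sigma$ have weight at most $w/(2r_2)$. Let $X_\sigma$ be
the union of the components $Y$ anchored in $\sigma$, and ignore $\sigma$ if
there are none. An anchor lies outside $U'$, so no range of $R$ contains
$\sigma$. By~(\ref{eq:net}), the ranges of $W$ that contain $\sigma$ have
weight at most $w/(2r_3)$. Therefore the set
$$
W_\sigma=\{\gamma\in W\setminus W_\tau\mid
\mbox{$\gamma$ meets $\sigma$, or $\pi^+$ crosses $\sigma$ for some prism
$\pi$ of $\gamma$}\}
$$
has weight at most $w/r_2$. The triples $(\Delta_\tau,X_\sigma,W_\sigma)$ go
to the second layer.

\smallskip\noindent\emph{Step 5: The third layer.}
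Fix $\tau$ and $\sigma$, put $W^\circ=W\setminus(W_\tau\cup W_\sigma)$, and
let $\gamma\in W^\circ$. The base of each prism $\pi$ of $\gamma$ either
misses $\tau$ or contains it. In the latter case one of $\pi^+$ and $\pi^-$
contains $\sigma$. Let $V_\gamma$ be the intersection of $\tau\times\reals$
with these sides, over all such $\pi$. The set $V_\gamma$ is vertically
convex, has constant complexity, and is disjoint from $\gamma$.

If $\gamma\in R\cap W^\circ$, then each component $Y\subseteq X_\sigma$
avoids $\gamma$, lies in $\tau\times\reals$, and has a point in $\sigma$. So
$X_\sigma\subseteq V_\gamma$, by~(\ref{eq:side}). By
Corollary~\ref{cor:vert} and~(\ref{eq:net}), the intersection of the sets
$V_\gamma$, over $\gamma\in R\cap W^\circ$, can be partitioned into
$O^*(r_3^e)$ elementary cells $s$. These cells cover $X_\sigma$. Let $W_s$
be the set of ranges of $W^\circ$ that meet $s$. It is the intersection of
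$W$ with a simple set, and it contains no range of $R$. Hence
$\nu(W_s)\le w/r_3$, by~(\ref{eq:net}). The triples
$(\Delta_\tau\cap s,X_\sigma\cap s,W_s)$ go to the third layer.

\smallskip
This completes the refinement. Let $(\Delta,X,W)$ be a triple of the
original layer. A point $x\in X\setminus U'$ lies in exactly three of the
triples derived from it, one in each new layer. Their range sets $W_\tau$,
$W_\sigma$, $W_s$ are disjoint subsets of $W$. A range of $W$ that contains
$x$ belongs to one of them, since if it is in $W^\circ$ then it meets $s$ at
$x$.

\smallskip\noindent\emph{Iterating.}
Start with the layer of weight $1$ that has $U=\emptyset$ and the single
triple $(\reals^d,\reals^d,Q)$. Refine every layer of weight greater than
$1/\rho$. This ends at depth at most $L$, with at most $3^L$ final layers.

Put $k'=(1+3\delta)k$. We claim that a layer of weight $w$ has at most
$r_3^{2k}w^{-k'}$ triples. Suppose this holds for a layer that is being
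refined. Its ancestors have larger weights, so $U'$ is a union of
$O((r_3/w)\log^2\rho)$ ranges. By the hypothesis on $\Gamma$, we have
$2H\le r_3^{2k}w^{-k}$ for large $\rho$. Hence
$N+2H\le2r_3^{2k}w^{-k'}$. Each of these triples produces
$O^*((r_1\cdots r_j)^e)$ triples of the $j$-th new layer. Since
$r_1\cdots r_j\le r_j^{1+2\delta}$ and $e\le k$, this factor is at most
$r_j^{k'}/2$ for large $\rho$. The claim follows.

All weights exceed $1/(\rho r_3)$. So every layer, and also the union of the
final layers, has at most $3^Lr_3^{2k}(\rho r_3)^{k'}\le\rho^{k+\eps}$
triples, if $\delta$ is small and $\rho$ is large. This also justifies the
assumption $N\le\rho^{k+1}$.

Let $U$ be the union of all the sampled ranges. There are
$O(\rho r_3\log^2\rho)\le\rho^2$ of them. Output the pair
$(X\setminus U,W)$ for each triple of each final layer. Property (i) holds
because the sets $X$ of a layer are disjoint. Property (ii) follows by
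induction from the observation after Step 5. For (iii), note that
$X\setminus U$ is a union of components of $\Delta\setminus U$. It is
therefore a union of cells of the CAD of $\Delta$ and the sampled ranges.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:covering}.}
We may assume $\eps\le1$. Let $Q$ be a nonempty finite set of
$(n/r^3)$-shallow ranges, and let $\nu$ be a distribution on $Q$. Apply
Lemma~\ref{lem:layers} with $\eps/2$ and $\rho=r^{1/k}\le r$. The set $U$
contains at most $n/r$ points of $P$. Cut each $X$, by intervals of the
lexicographic order of $\reals^d$, into at most $1+2r|X\cap P|/n$ pieces
with at most $n/r$ points each. By property (i) of the lemma there are
$O(r^{1+\eps/2})$ pieces in all. Together with $U$, they form a collection
that satisfies part (i) of the theorem.

Say that a collection \emph{serves} $\gamma$ if at most
$\kappa=r^{1-1/k+\eps}$ pairwise disjoint members of it cover $\gamma$. A
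range $\gamma\in Q$ is covered by $U$ and by the pieces of the pairs with
$\gamma\in W$, and these sets are disjoint. For a $\nu$-random range the
expected number of these pieces is $O(r^{1+\eps/2}/\rho)$. By Markov's
inequality, for large $r$ the collection serves a $\nu$-random range with
probability at least $1/2$. By the minimax theorem, there is a random
collection of this kind that serves each $\gamma\in Q$ with probability at
least $1/2$.

The members of a collection are unions of cells of one CAD, which has
$r^{O(1)}$ cells of bounded complexity. Whether the collection serves
$\gamma$ depends only on which of these cells $\gamma$ meets. So the ranges
induce $(jr)^{O(1)}$ patterns of service on any $j$ collections, and the
corresponding set system has VC-dimension $O(\log r)$. By
Lemma~\ref{lem:sample}, there are $O(\log^2r)$ collections such that each
$\gamma\in Q$ is served by one of them. Their union has at most $r^{1+\eps}$
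members, for large $r$, and serves all of $Q$.

None of these bounds depends on $Q$. Regard each member as a union of
$r^{O(1)}$ sets of $\KK_{b'}$, for a suitable constant $b'$. Containing at
most $n/r$ points of $P$ is a closed condition, and so is serving a given
range. Compactness and Lemma~\ref{lem:limit} now give a collection that
serves every $(n/r^3)$-shallow range. \hfill$\Box$

\paragraph{Proof of Theorem~\ref{thm:main}.}
Fix $\eps>0$ and a large constant $r$. We use Theorem~\ref{thm:covering}
with the exponent $k+\eps$, and put $\kappa=r^{1-1/k+2\eps}$. Consider a
node $v$ with a set $P_v$ of $n_v$ points, where $n_v$ exceeds a large
constant. Compute a $1/(2r^3)$-approximation $A$ of $P_v$ for the ranges and
for the sets described in part (i) of that theorem. The existence of the
collection $\CC$ for $A$ is a true first-order statement of constant size,
so we find $\CC$ in constant time. Create a child for each nonempty set
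$P_v\cap s$, $s\in\CC$. There are at most $r^{1+\eps}$ children, each with
at most $2n_v/r$ points. For large $r$, the storage and the preprocessing
time are thus $O(n^{1+2\eps})$.

At $v$, a query $\gamma$ searches, in constant time, for at most $\kappa$
pairwise disjoint members of $\CC$ that cover it, and continues to the
corresponding children. If there is no such cover, then $\gamma$ contains
more than $n_v/(2r^3)$ points of $P_v$. We then stop or scan $P_v$, as in
the proof of Theorem~\ref{thm:tree}. The covers are disjoint, so no point is
reached twice, and the scans cost $O(t)$. The number of nodes visited is
$O(\kappa^{\log_{r/2}n})=O(n^{1-1/k+3\eps})$. \hfill$\Box$

\paragraph{Discussion.}
The restriction $k\ge d-1$ is necessary. Chazelle and Rosenberg~\cite{CR}
proved that a pointer machine that answers simplex reporting queries in
$\reals^e$ in $O(n^\alpha+t)$ time needs $\Omega(n^{e(1-\alpha)-\eps})$
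storage, for every $\eps>0$. For $d\ge3$, consider the ranges
$S\times[0,\infty)$, where $S$ is a simplex in $\reals^{d-1}$. Any number of
them leave just one hole. For points on the hyperplane $x_d=1$, the queries
are simplex queries in $\reals^{d-1}$. With $O^*(n)$ storage this forces
$\alpha\ge1-1/(d-1)$. Simplices in $\reals^d$ show in the same way that
Theorem~\ref{thm:main} is tight at $k=d$. We do not claim a lower bound for
the values in between, or for emptiness queries.

\section{Fullness searching, ray shooting, and other applications}

Corollary~\ref{cor:vert} and Theorem~\ref{thm:tree} immediately give the
following result. By the preceding example, its exponent is optimal for
reporting on a pointer machine.

\begin{theorem}\label{thm:vert}
Let $\Gamma$ be a semi-algebraic family in $\reals^d$, $d\ge2$, whose ranges
have vertically convex complements. Then $n$ points can be preprocessed in
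$O(n\log n)$ time into a structure of size $O(n)$ that answers an emptiness
query in $O^*(n^{1-1/(d-1)})$ time, and a reporting query in $O(t)$ further
time.
\end{theorem}

\paragraph{From reporting to optimization.}
Suppose that a query $q$ assigns a semi-algebraic cost $\varphi_q(p)$ to
each point, and that the sets $\{p\in P\mid\varphi_q(p)<v\}$ can be reported
in $O^*(n^\alpha)+O(t)$ time, where $\alpha\ge1/2$. A standard sampling
argument finds a point of minimum cost within the same time bound. Store a
random sample of $O(\sqrt n\log n)$ points. With high probability it meets
every set $\{\varphi_q<v\}$ that contains more than $\sqrt n$ points of $P$.
Given $q$, compute the minimum cost $v$ in the sample, report the points of
smaller cost, and return the best point seen. The answer is always correct,
and with high probability all queries take $O^*(n^\alpha)$ time. The bounds
for optimization queries below are meant in this sense.

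\paragraph{Fullness searching and farthest points.}
Convex sets are vertically convex. The set of points within a given distance
of a convex set is again convex. Hence Theorem~\ref{thm:vert} yields:

\begin{corollary}
Fix a semi-algebraic family of convex sets in $\reals^d$, $d\ge3$. With
$O(n)$ storage, one can decide in $O^*(n^{1-1/(d-1)})$ time whether a query
set contains all of $P$, and report the $t$ outliers in $O(t)$ further time.
The point of $P$ farthest from a query set can also be found in
$O^*(n^{1-1/(d-1)})$ time.
\end{corollary}

\paragraph{Ray shooting amid balls.}
Represent a ball in $\reals^d$ by its center and radius, as a point of
$\reals^{d+1}$. Let its cost be the time at which the query ray first meets
it, or $+\infty$ if the ray misses it. Enlarging the radius cannot increase
the cost. So the sets $\{\varphi_q<v\}$ have vertically convex complements,
and Theorem~\ref{thm:vert} applies in $\reals^{d+1}$.

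\begin{corollary}
Ray shooting amid $n$ balls in $\reals^d$, $d\ge2$, takes $O^*(n^{1-1/d})$
time per query, with $O(n)$ storage and $O(n\log n)$ preprocessing.
\end{corollary}

\paragraph{Ranges in two and three dimensions.}
In the plane, the vertical decomposition of the complement of the union of
$m$ ranges has size proportional to $m$ plus the complexity of the union.
Theorem~\ref{thm:tree} with $k=1$ gives the next result. It applies, for
example, to the fat objects of~\cite{dB}.

\begin{corollary}
Let $\Gamma$ be a semi-algebraic family in the plane in which the union of
any $m$ ranges has complexity $O^*(m)$. With $O(n)$ storage, emptiness
queries take $O^*(1)$ time and reporting queries take $O^*(1)+O(t)$ time.
\end{corollary}

In $\reals^3$, the union of $m$ infinite cylinders of arbitrary radii has
complexity $O^*(m^2)$~\cite{Ez}. By the theorem of~\cite{AES26} quoted in
the introduction, its complement decomposes into $O^*(m^2)$ cells. We apply
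Theorem~\ref{thm:tree} with $k=2$, and take the distance to a line as the
cost.

\begin{corollary}
A set of $n$ points in $\reals^3$ can be stored in $O(n)$ space so that the
point nearest to a query line can be found in $O^*(n^{1/2})$ time.
\end{corollary}

\section{Conclusion}

Test sets are unnecessary for shallow semi-algebraic range searching, and
for exponents $k\ge d-1$ a count of the holes can take the place of a
decomposition. Several questions remain. Theorem~\ref{thm:main} uses
$O^*(n)$ rather than linear storage. By Theorem~\ref{thm:tree}, linear
storage would follow if its hypothesis implied a decomposition of the
complement of the union into $O^*(m^k)$ cells, which we have not proved. The
decompositions of Section~\ref{sec:dec} are not vertical decompositions, and
we give no efficient algorithm for constructing them; the size of vertical
decompositions in dimensions $d\ge5$ is not affected by our results.
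Finally, the constants hidden in our bounds are very large, and it would be
interesting to replace the factors $n^\eps$ by polylogarithmic ones.

\end{document}
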